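\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dvrp}{\ensuremath{\mathsf{DVRP}}\xspace}
\newcommand{\OPT}{\mathit{OPT}}
\newcommand{\LP}{\mathit{LP}}
\newcommand{\reg}{\mathsf{reg}}
\newcommand{\ex}{\mathsf{ex}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\eps}{\varepsilon}

\title{Approximation Algorithms and Nearly Tight Hardness\\
for Distance-Constrained Vehicle Routing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In {\em distance-constrained vehicle routing} (\dvrp), $n$ clients in a metric space must be
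covered by as few routes as possible, each starting at a depot and having length at most $D$.
The best known approximation ratios are $O(\log n)$, from greedy set cover, and
$O(\log D/\log\log D)$, due to Friggstad and Swamy. We show that the first is essentially
optimal and that the second can be improved exponentially.

We prove that \dvrp is NP-hard to approximate within $(\log n)^{1-\delta}$ for every
$\delta>0$, and that it has no $o(\log n/\log\log n)$-approximation unless
$\mathrm{NP}\subseteq\mathrm{DTIME}(m^{O(\log\log m)})$. We also determine the worst-case
integrality gap of its configuration LP, which is $\Theta(\log n)$. These lower bounds remain
true with $\log\log D$ in place of $\log n$.

Complementing them, we give a polytime {\em $O((\log\log D)^2)$-approximation algorithm}. Thus,
unless $\mathrm{P}=\mathrm{NP}$, the best ratio achievable for \dvrp is $(\log n)^{1-o(1)}$ as
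a function of $n$, and $(\log\log D)^{\Theta(1)}$ as a function of $D$.
\end{abstract}

\section{Introduction}\label{intro}
The {\em distance-constrained vehicle routing problem} (\dvrp), studied
since~\cite{LaporteDN84,LiSD92}, asks how many vehicles are needed to serve a set of clients
when the length of a route is limited. We are given a set $V$ of $n$ clients, a depot $r$, an
integer-valued metric $d$ on $V\cup\{r\}$, and a bound $D$. We seek the fewest paths that
start at $r$, have length at most $D$, and together visit every client. Requiring the
vehicles to return to the depot changes the approximability by at most a factor of $2$.

\dvrp is a set-cover problem in which finding the best set is an {\em orienteering} problem.
So the greedy algorithm applies, and so does the set-cover relaxation with one variable per
route, called the {\em configuration LP}. The known guarantees for general metrics are the
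following.
(1) Nagarajan and Ravi~\cite{NagarajanR12} obtained ratios of $O(\log n)$ and $O(\log D)$. They
also showed that $O(\log\frac1\eps)\cdot\OPT$ routes suffice if routes may have length
$(1+\eps)D$.
(2) Friggstad and Swamy~\cite{FriggstadS14} obtained a ratio of
$O\bigl(\min\{\OPT,\frac{\log D}{\log\log D}\}\bigr)$, which also holds relative to the
configuration LP.
(3) The strongest published hardness result that we know of is the factor $2$ that comes from
deciding whether one route suffices.

Friggstad and Swamy describe the gap between these bounds as a long-standing open problem,
and they raise the possibility that the metric structure makes the configuration LP stronger
than a general set-cover LP. Is the greedy bound the truth for \dvrp? How large can the
integrality gap be? And what is the right dependence on $D$?

\subsubsection*{Our contributions}
We answer the first question up to a $\log\log n$ factor, the second up to a constant factor,
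and the third up to the exponent of $\log\log D$. Let $\LP$ denote the optimal value of the
configuration LP.

\begin{enumerate}
\item {\bf Hardness of approximation.}
Our main result is that \dvrp is almost as hard to approximate as set cover.

\begin{theorem}[see Section~\ref{hardness}]\label{hardthm}
\leavevmode
\begin{enumerate}[(a),nosep]
\item For every constant $\delta>0$, it is NP-hard to approximate \dvrp within a factor of
$(\log n)^{1-\delta}$.
\item There is a constant $c>0$ such that \dvrp has no polytime
$c\cdot\frac{\log n}{\log\log n}$-approximation, unless
$\mathrm{NP}\subseteq\mathrm{DTIME}(m^{O(\log\log m)})$.
\end{enumerate}
Both statements also hold with $\log n$ replaced by $\log\log D$.
\end{theorem}

\item {\bf Integrality gap.}
For the configuration LP, the set-cover bound is tight.

\begin{theorem}[see Section~\ref{intgap}]\label{gapthm}
The worst-case integrality gap of the configuration LP for \dvrp is $\Theta(\log n)$. The
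instances attaining this bound also have gap $\Omega(\log\log D)$ and $\Omega(\log\LP)$.
\end{theorem}

\item {\bf Approximation algorithms.}
We improve exponentially the known guarantees in terms of $D$, $\OPT$, and $\eps$.

\begin{theorem}[see Section~\ref{algs}]\label{algthm}
In polynomial time, one can cover all clients using:
\begin{enumerate}[(a),nosep]
\item $O\bigl((\log\log D)^2\bigr)\cdot\LP$ rooted paths of length at most $D$;
\item $O\bigl(\log^2(2\LP)\bigr)\cdot\LP$ rooted paths of length at most $D$;
\item $O\bigl((\log\log\frac1\eps)^2\bigr)\cdot\LP$ rooted paths of length at most
$(1+\eps)D$, for any $0<\eps\leq\frac1{16}$.
\end{enumerate}
\end{theorem}
\end{enumerate}

\noindent
The difficulty of \dvrp therefore depends sharply on the size of the numbers. With
polynomially bounded distances it admits an $O((\log\log n)^2)$-approximation, while with
polynomially many bits per distance the greedy algorithm is nearly optimal. We leave two gaps
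open: the $\log\log n$ factor in Theorem~\ref{hardthm}\,(b), and the exact exponent of
$\log\log D$, which lies between $1$ and $2$.

\subsubsection*{Technical overview}
One step of our lower bounds resembles the adaptivity-gap construction of Alem\'an Espinosa and
Swamy~\cite{EspinosaS24} for correlated knapsack orienteering, which builds on one of Bansal
and Nagarajan~\cite{BansalN14}. In that construction, distances shrink geometrically down a
tree, so the budget never permits a step back. Job sizes are geometrically separated, so one
illegitimate size outweighs the sum of all legitimate ones. In this way, numerical budgets
enforce a combinatorial rule about which moves can be combined. We use a similar device in a
deterministic covering problem.

\subparagraph*{From budgets to tiers.}
We let the slack $D-d(r,v)$ shrink geometrically along the clients, and we put geometrically
separated tolls on the edges. The bound $D$ then says precisely that a path moves forward in
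a given acyclic digraph, and that it ends before any arc it has used ``expires''
(Lemma~\ref{expiry}). A path that is about to end can use many arcs, while a path that has
far to go can use few. Repeating one gadget many times yields a fleet with several {\em
tiers}: a few agile vehicles, and geometrically more vehicles that are less and less agile.
We capture this by a problem that we call {\em tiered covering}. At level $t$, time is divided
into {\em epochs}, and a solution selects $k_t$ colors in each epoch. An item is covered if
one of its colors is selected (Theorem~\ref{tierthm}).

\subparagraph*{Integrality gap and hardness.}
We connect the colors of consecutive levels by an expander. This gives an instance with $\ell$
levels and only $2^{O(\ell)}$ items, in which some item survives even if a quarter of the
colors is selected in every epoch (Lemma~\ref{freelem}). Fractionally, it is enough to select
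each color to an extent of $1/\ell$, so the gap is $\Omega(\ell)$.

The obstacle to turning this into a hardness result is that a solution may change its
selection from one epoch to the next, so we cannot read off a single assignment from it. We
reduce from label cover and use two groups of levels, which avoid this obstacle in different
ways. The {\em lower levels} form a copy of the gap instance, whose analysis holds in every
epoch and does not involve labels. A code ensures that each item surviving these levels
leaves only $O(q)$ labels of the current vertex unaccounted for, where $q$ is the intended
gap. Each of the $O(q)$ {\em upper levels} then tests one of these labels against a
neighboring vertex. Their budgets are small enough that a union bound over the upper levels is
affordable. With alphabet size $Q$, each of the $O(q\log Q)$ lower levels multiplies the size
by a constant, and each upper level multiplies it by $\poly(qQ)$. The total blowup is thus
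$(qQ)^{O(q)}$.

\subparagraph*{Algorithms.}
As in~\cite{FriggstadS14,EspinosaS24}, we solve a configuration LP using an orienteering
oracle and round {\em regrets} geometrically. This sorts the fractional paths into
$M=O(\log D)$ classes. Paths with a common regret bound can be rounded with
constant loss~\cite{FriggstadS14}. The classes that a client can use form a {\em prefix} of
the sorted order. Each prefix is a union of $O(\log M)$ dyadic intervals, and each class lies
in $O(\log M)$ dyadic intervals. Rounding each interval separately therefore loses a factor of
$O(\log^2M)$.

\subsubsection*{Related work}
\begin{itemize}
\item {\bf Trees and regret-bounded routing.}
On trees, \dvrp admits a $2$-approximation~\cite{NagarajanR12}, a ratio of about $1.691$ in
pseudo-polynomial time~\cite{DufayMZ23}, and a bicriteria approximation
scheme~\cite{BeckerP19}. Bounding the regret of each path, in place of its length, gives a
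problem with a constant-factor approximation in general metrics~\cite{FriggstadS14}. See
\cite{ZhaoX26} for a $4$-approximation and~\cite{ChristallaT26} for asymmetric metrics.

\item {\bf Covering with unequal resources.}
The closest precursor of our gap instance is due to Gupta, Kumar, and
Panigrahi~\cite{GuptaKP23}. For weighted $k$-server with $\ell$ weight classes, they use
nested phases to show that the natural LP needs nearly $\ell$-fold resource augmentation. Their
phases run through all subsets of a given size, and they point out that this exponential
growth obstructs a hardness proof for more than two classes. The nested epochs of tiered
covering follow their construction. What we add is constant growth per level and a way to
embed label cover. Merging classes into geometrically growing groups is familiar from
non-uniform $k$-center~\cite{ChakrabartyGK16} and from the logarithmic method for data
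structures~\cite{BentleyS80}.

\item {\bf Hardness of set cover.}
Our use of label cover follows Lund and Yannakakis~\cite{LundY94} and Feige~\cite{Feige98}.
The code in Lemma~\ref{codelem} is a variant of the random codes used for zero-error list
decoding~\cite{Elias88}. Applying parallel repetition to the instances
of~\cite{MoshkovitzR10}, in order to obtain NP-hardness, is due to Dinur and
Steurer~\cite{DinurS14}.
\end{itemize}

\section{Preliminaries and notation}\label{prelim}
We write $[k]$ for $\{1,\ldots,k\}$, and $\log$ is to base $2$. We assume that $D\geq16$ and
that $d(r,v)\leq D$ for all $v\in V$. A path is {\em rooted} if it starts at $r$. It is {\em
feasible} if it is rooted and its length $d(P)$ is at most $D$. Let $\OPT$ be the least number
of feasible paths that cover $V$.

A feasible path closes up to a tour of length at most $2D$. Conversely, cutting a tour of
length at most $2D$ at its midpoint gives two feasible paths. The same holds for fractional
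solutions, so all our results apply to the tour version as well.

\subparagraph*{The configuration LP.}
With $P$ ranging over the feasible paths, this is
\begin{equation}
\min\ \sum_Px_P\qquad\text{s.t.}\qquad\sum_{P\ni v}x_P\geq1\quad\forall v\in V,\qquad x\geq0.
\tag{P}\label{lp}
\end{equation}
Note that $1\leq\LP\leq\OPT\leq n$. The following lemma is standard, and we recall its proof in
Section~\ref{deferred}.

\begin{lemma}\label{lpsolve}
One can compute in polytime a feasible solution to \eqref{lp} of value at most $4\LP$.
\end{lemma}

\subparagraph*{Slack and regret.}
The {\em slack} of a client $v$ is $\sigma_v:=D-d(r,v)$. The {\em regret} of a rooted path $P$
ending at $v$ is $\reg(P):=d(P)-d(r,v)$. By the triangle inequality, deleting clients from a
rooted path does not increase its regret. For a nonempty set $S\subseteq V$ and an integer
$R\geq0$, let $\LP(S,R)$ be the optimal value of the analogue of \eqref{lp} in which $S$ must be
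covered, using rooted paths on $S\cup\{r\}$ of regret at most $R$.

\begin{theorem}[Friggstad and Swamy~\cite{FriggstadS14}]\label{rvrp}
Given $S$ and $R$, one can compute in polytime $O\bigl(\LP(S,R)\bigr)$ rooted paths on
$S\cup\{r\}$, each of regret at most $R$, that cover $S$.
\end{theorem}

\subparagraph*{Mixing maps.}
For a real-valued function $f$ on a finite set, $\E f$, $\Var f$, and $\|f\|^2=\E f^2$ refer to
the uniform distribution, as do inner products. We need the following consequence of explicit
expanders, whose proof is also in Section~\ref{deferred}.

\begin{lemma}\label{mix}
For every $0<\eta\leq\frac14$, there is an integer $W$ with $8\leq W\leq\eta^{-O(1)}$ for which
the following holds. Given a set $X$ whose size is a perfect square, one can construct in
$\poly(|X|,W)$ time a set $Y$ of size $W^2|X|$ and maps $\phi_1,\ldots,\phi_W:Y\to X$ such
that:
\begin{enumerate}[(a),nosep]
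\item every $x\in X$ has exactly $W^2$ preimages under each $\phi_w$;
\item for all $f_1,\ldots,f_W:X\to\mathbb R$, the function
$\bar f:=\frac1W\sum_wf_w\circ\phi_w$ satisfies
$\Var\bar f\leq\eta^2\cdot\frac1W\sum_w\|f_w\|^2$.
\end{enumerate}
\end{lemma}

\section{Reducing tiered covering to \dvrp}\label{tiers}
Both of our lower bounds go through the following problem.

\begin{definition}\label{tierdef}
A {\em tiered instance} with $T\geq2$ levels has a nonempty, finite, linearly ordered set
$\Gamma$ of {\em items}. For each $t\in[T]$, it has a partition of $\Gamma$ into intervals called
{\em level-$t$ epochs}, a coloring $c_t:\Gamma\to C_t$, and an integer budget $k_t\geq1$. We
require that there be only one level-$T$ epoch, and that for all $t<T$:
\begin{enumerate}[label=(T\arabic*),nosep]
\item each level-$t$ epoch is contained in a level-$(t+1)$ epoch;\label{nest}
\item two items in the same level-$t$ epoch that agree in $c_{t+1}$ also agree in
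$c_t$;\label{refine}
\item $k_{t+1}\geq2k_t$.\label{double}
\end{enumerate}
An {\em $\alpha$-selection} chooses, for every $t$ and every level-$t$ epoch $\tau$, a set
$F_\tau\subseteq C_t$ of at most $\alpha k_t$ colors. (Epochs of different levels count as
different, even if they are equal as sets.) An item $g$ is {\em covered at level $t$} if
$c_t(g)\in F_\tau$, where $\tau$ is its level-$t$ epoch. An {\em $\alpha$-cover} is an
$\alpha$-selection under which every item is covered at some level.
\end{definition}

\begin{theorem}\label{tierthm}
Consider a tiered instance, and let $A:=\sum_tk_t$. One can construct in $\poly(A|\Gamma|)$ time
a \dvrp instance with $n=A|\Gamma|$ clients and $D=(2n)^{n+1}$ such that:
\begin{enumerate}[(a),nosep]
\item if there is a $1$-cover, then $\OPT\leq2A$;
\item if $\sum_tk_t/|C_t|\geq1$, then $\LP\leq2A$;
\item if there is no $\alpha$-cover, then $\OPT>\alpha A/2$.
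\end{enumerate}
\end{theorem}

Note that $\log\log D=\Theta(\log n)$ in these instances. We first isolate the step that resembles
the construction in~\cite{EspinosaS24}. Let $H$ be a digraph on $[n]$, where $n\geq2$, in which every
arc $e=(i,j)$ has $i<j$ and carries an {\em expiry} $\ex(e)\in[n]$. Call a directed path of $H$
{\em timely} if its last vertex is at most $\ex(e)$ for every arc $e$ on it. In particular, a
single vertex is a timely path.

\begin{lemma}\label{expiry}
One can construct in $\poly(n)$ time a \dvrp instance with client set $[n]$ and
$D=(2n)^{n+1}$ such that: (i) prepending $r$ to a timely path gives a feasible path; and (ii) the
clients of any feasible path all lie on one timely path.
\end{lemma}

\begin{proof}
Identify $r$ with $0$. For $0\leq i\leq n$, let $s_i:=(2n)^{n+1-i}$ and $h_i:=D-s_i$, so that
$h_0=0$. Form an undirected graph $G$ as follows. For each $i\in[n]$, add an edge $\{0,i\}$ of
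length $h_i$. For each arc $e=(i,j)$ of $H$, add an edge $\{i,j\}$ of length
$h_j-h_i+s_{\ex(e)}/n$. All lengths are positive integers. Let $d$ be the shortest-path metric
of $G$.

Consider a walk in $G$ that goes from $0$ to the first vertex of a directed path $P$ of $H$, and
then follows $P$. If $P$ ends at $j$, the length of this walk is
\begin{equation}
D-s_j+\frac1n\sum_{e\in P}s_{\ex(e)}.\label{toll}
\end{equation}
If $P$ is timely, the sum has fewer than $n$ terms, each at most $s_j$. So \eqref{toll} is at most
$D$, which proves (i). If $P$ is not timely, one term is at least $2ns_j$, and \eqref{toll}
exceeds $D$.

For (ii), expand a feasible path into a walk in $G$ of length at most $D$. Every edge $\{i,j\}$
has length at least $|h_j-h_i|$. So a walk from $0$ that takes a step from $j$ to some $i<j$ has
length at least $h_j+(h_j-h_i)=D-2s_j+s_i>D$. Hence our walk only moves to larger indices. It
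therefore has the form considered above, and its directed path is timely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tierthm}]
For items $g,g'$, write $g\prec_tg'$ if $g$ precedes $g'$, and either they lie in different
level-$t$ epochs or $c_t(g)=c_t(g')$. By \ref{nest} and \ref{refine}, $g\prec_{t+1}g'$ implies
$g\prec_tg'$. Let $A_0:=0$ and $A_t:=k_1+\dots+k_t$. By \ref{double}, we have $A_t\leq2k_t$.

The vertices of $H$ are $A$ copies of $\Gamma$, numbered copy by copy and in order within each
copy. Every vertex has an arc with expiry $n$ to every vertex of a later copy. Within copy $j$,
there is an arc $(g,g')$ whenever $g\prec_1g'$. The {\em level} of this arc is the largest $t$
with $g\prec_tg'$, and its expiry is the last vertex of copy $\min\{j+A_t-1,A\}$. We apply
Lemma~\ref{expiry} to $H$. Then $\OPT$ is the least number of timely paths that cover $H$.

For part (a), we use vehicles $i=1,\ldots,2A-1$. In copy $j$, vehicle $i$ {\em works at level
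$t$} if $A_{t-1}\leq i-j<A_t$, and it skips the copy if there is no such $t$. Exactly $k_t$
vehicles work at level $t$ in each copy. In each level-$t$ epoch $\tau$ of the copy, distribute
the colors of $F_\tau$ among these vehicles, at most one per vehicle. A vehicle visits all
items of $\tau$ that have its color. Every vertex of $H$ is then visited.

Suppose that vehicle $i$ works at level $t$ in copy $j$. The items it visits consecutively in
this copy are related by $\prec_t$, so they are joined by arcs of level at least $t$. These arcs
expire no earlier than the end of copy $\min\{j+A_t-1,A\}\geq\min\{i,A\}$. Vehicle $i$ visits no
copy after $\min\{i,A\}$, so its path, if nonempty, is timely.

For part (b), use the same vehicles, but let a vehicle working at level $t$ take a uniformly
random color of $C_t$ in each level-$t$ epoch. The paths are still timely, and each vertex lies
on $\sum_tk_t/|C_t|\geq1$ of them in expectation. Setting $x_P$ to the expected number of
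vehicles that follow $P$ gives a solution to \eqref{lp} of value at most $2A$.

For part (c), suppose that at most $\alpha A/2$ timely paths cover $H$. Let $N(j,t)$ be the
number of these paths that end in one of the copies $j,\ldots,j+A_t-1$. We claim that some
$j\in[A]$ satisfies $N(j,t)\leq\alpha A_t/2$ for all $t$. If not, start at $j=1$, and repeatedly
pick a violating $t$ and advance $j$ by $A_t$, until $j>A$. The ranges encountered are disjoint
and have total length at least $A$. So there are more than $\alpha A/2$ paths, a contradiction.

Fix such a $j$. A path that meets copy $j$ ends in some copy $i\geq j$. Give it the level $t$ for
which $A_{t-1}\leq i-j<A_t$. At most $N(j,t)\leq\alpha k_t$ paths get level $t$. An arc of copy
$j$ whose level is less than $t$ expires before copy $i$, so a level-$t$ path does not use it.
Consecutive items of this path in copy $j$ are therefore related by $\prec_t$. Since epochs are
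intervals, all its items in one level-$t$ epoch $\tau$ have the same color $c_t$. Put this color
in $F_\tau$. The paths cover copy $j$, so we obtain an $\alpha$-cover.
\end{proof}

\section{An integrality-gap lower bound for \dvrp}\label{intgap}
We now prove Theorem~\ref{gapthm}. The structure built here is used again in
Section~\ref{hardness}.

Let $W_0$ be the constant $W$ that Lemma~\ref{mix} gives for $\eta=\frac14$. Fix a perfect
square $q$ and an integer $\ell\geq2$. The {\em $(q,\ell)$-tower} starts with $X_1:=[q]$. For
$t=2,\ldots,\ell$, we apply Lemma~\ref{mix} to $X_{t-1}$ with $\eta=\frac14$ to obtain a set $X_t$
and maps $\phi_{t,w}:X_t\to X_{t-1}$, for $w\in[W_0]$. Thus $|X_t|=qW_0^{2(t-1)}$, which is again
a square.

A {\em thread} is a tuple $\theta=(x_\ell;w_\ell,\ldots,w_2)\in X_\ell\times[W_0]^{\ell-1}$. We
say that it {\em starts at} $x_\ell$. It determines points $x_{\ell-1},\ldots,x_1$ by the rule
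$x_{t-1}=\phi_{t,w_t}(x_t)$. There are $qW_0^{3(\ell-1)}$ threads.

\begin{lemma}\label{freelem}
For every $t\in[\ell]$ and every sequence $\omega=(w_\ell,\ldots,w_{t+1})$, let
$F_\omega\subseteq X_t$ be a set of size at most $|X_t|/4$. Call a thread {\em free} if
$x_t\notin F_{(w_\ell,\ldots,w_{t+1})}$ for all $t\in[\ell]$. Then at least half of the points of
$X_\ell$ start a free thread.
\end{lemma}

\begin{proof}
For $\omega=(w_\ell,\ldots,w_{t+1})$, define $O_\omega\subseteq X_t$ by induction on $t$. If
$t=1$, let $O_\omega:=X_1\setminus F_\omega$. Otherwise, let
\[
O_\omega:=\bigl\{x\in X_t\setminus F_\omega:\ \phi_{t,w}(x)\in O_{(\omega,w)}\text{ for some
}w\in[W_0]\bigr\}.
\]
When $t=\ell$, the sequence $\omega$ is empty, and every point of $O_\omega$ starts a free thread.
So it suffices to show that $|O_\omega|\geq|X_t|/2$ always holds.

This is clear for $t=1$. For $t>1$, apply Lemma~\ref{mix} with $f_w$ the indicator of
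$O_{(\omega,w)}$. We get $\E\bar f\geq\frac12$ by induction, and $\Var\bar f\leq\frac1{16}$. By
Chebyshev's inequality, $\bar f$ vanishes on at most a quarter of $X_t$. Every point outside
$F_\omega$ at which $\bar f$ is positive lies in $O_\omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gapthm}]
The upper bound is the usual one for set-cover LPs. For the lower bound, let $\ell\geq4$ be a
perfect square, and take the $(\ell,\ell)$-tower. The items are its threads, sorted
lexicographically by $(w_\ell,\ldots,w_2)$ with ties broken arbitrarily. A level-$t$ epoch consists
of the threads with a given prefix $(w_\ell,\ldots,w_{t+1})$. Let $C_t:=X_t$, $c_t(\theta):=x_t$,
and $k_t:=|X_t|/\ell=W_0^{2(t-1)}$. Conditions \ref{nest} and \ref{double} are immediate.
Condition \ref{refine} holds because $w_{t+1}$ is constant on a level-$t$ epoch, so there
$x_{t+1}$ determines $x_t$.

We have $\sum_tk_t/|C_t|=1$, and by Lemma~\ref{freelem} there is no $\frac\ell4$-cover.
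Theorem~\ref{tierthm} gives a \dvrp instance with $\LP\leq2A$ and $\OPT>\ell A/8$. Its
integrality gap exceeds $\ell/16$, while $n=2^{\Theta(\ell)}$, $\LP\leq n$, and
$\log\log D=\Theta(\ell)$.
\end{proof}

\section{Hardness of approximation for \dvrp}\label{hardness}
An instance of {\em label cover} consists of a bipartite multigraph $(U_1,U_2,E)$ without
isolated vertices, an alphabet $[Q]$ with $Q\geq2$, and a map $\pi_e:[Q]\to[Q]$ for every edge
$e$. A labeling $\psi:U_1\cup U_2\to[Q]$ {\em satisfies} the edge $e=(u,v)$, where $u\in U_1$ and
$v\in U_2$, if $\pi_e(\psi(u))=\psi(v)$. The {\em value} of the instance is the largest fraction
of edges that a labeling can satisfy. The core of this section is the following reduction.

\begin{theorem}[Main reduction]\label{mainredn}
There is a constant $c_0>0$ for which the following holds. Given a label-cover instance with $N$
edges and alphabet $[Q]$, and a perfect square $q\geq4$, one can construct in time
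$\poly(N)\cdot(qQ)^{O(q)}$ a tiered instance with $A|\Gamma|\leq\poly(N)\cdot(qQ)^{O(q)}$ such
that:
\begin{enumerate}[(a),nosep]
\item if the value is $1$, then there is a $1$-cover;
\item if the value is at most $c_0/q^3$, then there is no $\frac q4$-cover.
\end{enumerate}
\end{theorem}

We first show how this yields Theorem~\ref{hardthm}. We use two known results.

\begin{theorem}[Moshkovitz and Raz~\cite{MoshkovitzR10}]\label{mr}
There is a constant $c_1\geq1$ with the following property. For any $\rho$ with
$\frac1{\log m}\leq\rho\leq\frac1{16}$, a 3CNF formula of size $m$ can be transformed, in time
$\poly(m,Q)$, into a label-cover instance with $\poly(m)$ edges and $\log Q\leq\rho^{-c_1}$. The
instance has value $1$ if the formula is satisfiable, and value at most $\rho$ otherwise.
\end{theorem}

\begin{theorem}[Dinur and Steurer~\cite{DinurS14}]\label{ds}
If a label-cover instance has value at most $\rho\leq1$, then its $k$-fold parallel repetition has
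value at most $\bigl(\frac{2\sqrt\rho}{1+\rho}\bigr)^{k/2}\leq(4\rho)^{k/4}$.
\end{theorem}

The $k$-fold repetition has $N^k$ edges and alphabet size $Q^k$, and it has value $1$ if the
original instance does.

\begin{proof}[Proof of Theorem~\ref{hardthm}]
Theorems~\ref{mainredn} and~\ref{tierthm} together map label-cover instances of value $1$ to
\dvrp instances with $\OPT\leq2A$. They map instances of value at most $c_0/q^3$ to \dvrp
instances with $\OPT>qA/8$. A $\frac q{16}$-approximation algorithm distinguishes the two cases.
It remains to set the parameters, for a formula of sufficiently large size $m$.

For part (a), we may assume that $\delta<1$. Apply Theorem~\ref{mr} with
$\rho=(\log m)^{-\delta/(2c_1)}$, and repeat the result $k=\lceil32c_1/\delta\rceil$ times. This
takes polynomial time. The new instance has $N=\poly(m)$ and $\log Q=O((\log m)^{\delta/2})$, and
its value is either $1$ or $O((\log m)^{-4})$. Choose a square
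$q=\Theta((\log m)^{1-\delta/2})$. The latter value is then below $c_0/q^3$, and
$(qQ)^{O(q)}=\poly(m)$. So the whole reduction runs in polynomial time, $\log n=O(\log m)$, and
$(\log n)^{1-\delta}=o(q)$.

For part (b), choose a square $q=\Theta(\log m)$. Apply Theorem~\ref{mr} with $\rho=\frac1{16}$,
and repeat the result $k=O(\log q)$ times, so that $2^{-k/2}\leq c_0/q^3$. Now $N=m^{O(\log q)}$
and $Q=q^{O(1)}$. Both the running time and $n$ are bounded by
$2^{O(q\log q)}=m^{O(\log\log m)}$. Hence $\log n/\log\log n=O(q)$.

In both parts $\log\log D=\Theta(\log n)$, which gives the last statement.
\end{proof}

\subsection{The construction}
We start with two normalizations that do not change the value. First, we make $Q$ a perfect square
by adding labels, which each $\pi_e$ treats in the same way as label $1$. Second, we replace each
$v\in U_2$ by $\deg(v)$ clones, each of which inherits all edges of $v$. From now on, $U_2$ denotes
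the set of clones. A {\em random edge} is drawn by choosing $v\in U_2$ uniformly and then a uniform
edge at $v$, and the value is measured with respect to this distribution. A labeling of the clones
amounts to a randomized labeling of the original vertices, so the value is indeed preserved. There
are now at most $N^2$ edges.

Throughout, let
\[
\gamma:=\lceil3\ln W_0\rceil+1,\quad\ell:=\lceil2q\ln Q\rceil,\quad z:=2\gamma q,\quad
T:=\ell+z,\quad\eta:=\frac1{16zQ},\quad c_0:=\frac1{(8\gamma)^2}.
\]
Note that $\gamma$ and $c_0$ are absolute constants.

\subparagraph*{Lower levels.}
Levels $1,\ldots,\ell$ use the $(q,\ell)$-tower. For each $t\leq\ell$, fix a map
$\beta_t:X_t\to[q]$ all of whose fibers have size $|X_t|/q$.

\begin{lemma}\label{codelem}
One can compute in time $(qQ)^{O(q)}$ a map $\kappa:[Q]\times[\ell]\to[q]$ such that, for every
thread $\theta$, the set
\[
Z(\theta):=\bigl\{a\in[Q]:\ \kappa(a,t)\neq\beta_t(x_t)\text{ for all }t\in[\ell]\bigr\}
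\]
has fewer than $z$ elements.
\end{lemma}

\begin{proof}
Choose the values of $\kappa$ independently and uniformly. For a thread $\theta$ and a set
$Z\subseteq[Q]$ of size $z$, we have
$\Pr[Z\subseteq Z(\theta)]=(1-\frac1q)^{\ell z}\leq e^{-2\gamma\ell}$. Since $q<e^\ell$, the number
of threads is less than $e^\ell W_0^{3\ell}\leq e^{\gamma\ell}$. The number of sets $Z$ is at most
$Q^z\leq e^{\gamma\ell}$. So the expected number of pairs $(\theta,Z)$ with $Z\subseteq Z(\theta)$
is less than $1$.

After some values of $\kappa$ are fixed, the conditional expectation of this number is a sum of at
most $e^{2\gamma\ell}=Q^{O(q)}$ terms, each of which is zero or a power of $1-\frac1q$. The method
of conditional expectations therefore finds a map with no such pair in the stated time.
\end{proof}

\subparagraph*{Upper levels.}
Let $W_1=(qQ)^{O(1)}$ be the integer that Lemma~\ref{mix} gives for $\eta$. For
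$t=\ell+1,\ldots,T$, apply that lemma to $X_{t-1}$ to obtain a set $Y_t$ and maps
$\phi_{t,w}:Y_t\to X_{t-1}$, for $w\in[W_1]$. Then set $X_t:=Y_t\times[Q]$, whose size is again a
square.

\subparagraph*{Items, epochs, and colors.}
Consider a tuple $(e;x_T;w_T,\ldots,w_2)$, where $e=(u,v)$ is an edge, $x_T\in X_T$,
$w_t\in[W_1]$ for $t>\ell$, and $w_t\in[W_0]$ for $t\leq\ell$. For $t=T,\ldots,\ell+1$, write
$x_t=(y_t,b_t)$ and let $x_{t-1}:=\phi_{t,w_t}(y_t)$. This leads to the thread
$\theta=(x_\ell;w_\ell,\ldots,w_2)$, which determines the remaining points $x_t$. We include the
tuple as an {\em item} if
\begin{equation}
\pi_e\bigl(Z(\theta)\bigr)\subseteq\{b_{\ell+1},\ldots,b_T\}.\label{itemcond}
\end{equation}
We sort the items lexicographically by the key $(w_T,\ldots,w_{\ell+1},u,w_\ell,\ldots,w_2)$,
breaking ties arbitrarily. A level-$t$ epoch consists of the items whose keys share the prefix
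given below.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|ccc}
level & prefix & color $c_t$ & budget $k_t$\\\hline
$t\leq\ell$ & $(w_T,\ldots,w_{\ell+1},u,w_\ell,\ldots,w_{t+1})$ & $x_t\in X_t$ & $|X_t|/q$\\
$t>\ell$ & $(w_T,\ldots,w_{t+1})$ & $(v,x_t)\in U_2\times X_t$ & $|U_2|\cdot|Y_t|$
\end{tabular}
\end{center}
Thus a lower-level epoch knows $u$ but not $v$, while an upper-level color records $v$ but not
$u$.

Condition \ref{nest} is clear. On a level-$t$ epoch, $w_{t+1}$ is constant, so $c_{t+1}$ determines
$c_t$; this gives \ref{refine}. The budgets grow by a factor of at least $64$ per level, which
gives \ref{double}. Finally, $|X_T|=qW_0^{2(\ell-1)}(W_1^2Q)^z$, and there are
$W_0^{\ell-1}W_1^z$ sequences $(w_T,\ldots,w_2)$. Both quantities are $(qQ)^{O(q)}$, so the size and
running time are as stated in Theorem~\ref{mainredn}.

\subsection*{Proof of Theorem~\ref{mainredn}\,(a): completeness}
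Let $\psi$ satisfy every edge. In an epoch of level $t\leq\ell$ whose prefix contains $u$, select
the $|X_t|/q$ colors $x$ with $\beta_t(x)=\kappa(\psi(u),t)$. In an epoch of level $t>\ell$, select
the $|U_2||Y_t|$ colors $(v,(y,b))$ with $b=\psi(v)$.

Consider an item with edge $e=(u,v)$ and thread $\theta$. If $\psi(u)\notin Z(\theta)$, the item is
covered at a lower level, by the definition of $Z(\theta)$. Otherwise, \eqref{itemcond} shows that
$\psi(v)=\pi_e(\psi(u))$ equals $b_t$ for some $t>\ell$, and the item is covered at level
$t$.\qed

\subsection*{Proof of Theorem~\ref{mainredn}\,(b): soundness}
Suppose that the value is at most $\eps:=c_0/q^3$, and fix a $\frac q4$-selection. We identify
epochs with their prefixes, and set $F_\tau:=\emptyset$ if no item has prefix $\tau$. We will
describe a random item, and show that it is covered with probability less than $1$.

Fix $\omega=(w_T,\ldots,w_{\ell+1})$ and $u\in U_1$. The sets selected in the lower-level epochs
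whose prefixes begin with $(\omega,u)$ satisfy the hypothesis of Lemma~\ref{freelem}. For
$x\in X_\ell$, let $\theta(\omega,u,x)$ be a thread starting at $x$ that is free with respect to
these sets, if one exists. Otherwise, let it be any thread starting at $x$. By
Lemma~\ref{codelem}, we can choose labels $a_t(\omega,u,x)$, for $t=\ell+1,\ldots,T$, that include
all of $Z(\theta(\omega,u,x))$. The random item is generated from the bottom up.
\begin{enumerate}[nosep]
\item Independently choose a random edge $e=(u,v)$, a uniform $\omega$, and a uniform
$x_\ell\in X_\ell$.
\item Take $w_\ell,\ldots,w_2$ from the thread $\theta(\omega,u,x_\ell)$. For each $t>\ell$, set
$b_t:=\pi_e\bigl(a_t(\omega,u,x_\ell)\bigr)$.
\item For $t=\ell+1,\ldots,T$, choose $y_t$ uniformly from $\phi_{t,w_t}^{-1}(x_{t-1})$, and set
$x_t:=(y_t,b_t)$.
\end{enumerate}
The tuple $(e;x_T;w_T,\ldots,w_2)$ satisfies \eqref{itemcond}, so it is an item. By
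Lemma~\ref{freelem},
\begin{equation}
\Pr[\text{the item is covered at some level }t\leq\ell]\leq\tfrac12.\label{lowerbd}
\end{equation}

For $t>\ell$, let $\tau_t=(w_T,\ldots,w_{t+1})$ be the level-$t$ epoch of the random item. For a
level-$t$ epoch $\tau$, let $p_\tau(v,b)$ be the fraction of $y\in Y_t$ for which
$(v,(y,b))\in F_\tau$. The budget gives
\begin{equation}
\sum_{v\in U_2}\sum_{b\in[Q]}p_\tau(v,b)\leq\frac q4\cdot|U_2|.\label{listbd}
\end{equation}
The next lemma says that the selection gains little by looking at $y_t$. The one after it says
that the selection rarely guesses $b_t$.

\begin{lemma}\label{hidelem}
For every $t>\ell$, we have
$\Pr[\text{the item is covered at level }t]\leq\E\bigl[p_{\tau_t}(v,b_t)\bigr]+\frac1{8z}$.
\end{lemma}

\begin{proof}
For $\ell\leq t\leq T$, condition on $e$ and $w_T,\ldots,w_{t+1}$. Let $\nu_t$ be the density of
$x_t$ under this conditioning, with respect to the uniform distribution on $X_t$. We prove by
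induction on $t$ that $\|\nu_t\|^2\leq2Q$ for every such conditioning, and we obtain the lemma along
the way. For $t=\ell$, we have $\nu_\ell\equiv1$.

Let $t>\ell$. All probabilities below are conditioned on $e$ and $w_T,\ldots,w_{t+1}$, so $v$ and
$\tau_t$ are fixed and $w_t$ is uniform. For $w\in[W_1]$ and $b\in[Q]$, define a function on
$X_{t-1}$ by
\[
f_{w,b}(x):=|X_{t-1}|\cdot\Pr[x_{t-1}=x,\ b_t=b\mid w_t=w].
\]
These functions are nonnegative, and $\sum_bf_{w,b}$ is the density $\nu_{t-1}$ for the
conditioning that includes $w_t=w$. By induction,
$\sum_b\|f_{w,b}\|^2\leq\|\sum_bf_{w,b}\|^2\leq2Q$.

Given all earlier choices, $y_t$ is uniform among the $W_1^2=|Y_t|/|X_{t-1}|$ preimages of
$x_{t-1}$ under $\phi_{t,w_t}$. Therefore
\[
G_b(y):=|Y_t|\cdot\Pr[y_t=y,\ b_t=b]=\frac1{W_1}\sum_wf_{w,b}\bigl(\phi_{t,w}(y)\bigr).
\]
The mean of $G_b$ is $\mu_b:=\Pr[b_t=b]$. Applying Lemma~\ref{mix}\,(b) for each $b$ and summing, we
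get $\sum_b\Var G_b\leq2Q\eta^2$. Since $\nu_t(y,b)=Q\cdot G_b(y)$, it follows that
\[
\|\nu_t\|^2=Q\sum_b\bigl(\mu_b^2+\Var G_b\bigr)\leq Q\bigl(1+2Q\eta^2\bigr)\leq2Q.
\]
This completes the induction.

Now let $\chi_b$ be the indicator of $\{y\in Y_t:(v,(y,b))\in F_{\tau_t}\}$. Its mean is
$p_{\tau_t}(v,b)$ and its norm is at most $1$. Using the Cauchy--Schwarz inequality twice, the
probability that the item is covered at level $t$ is
\[
\sum_b\langle G_b,\chi_b\rangle\leq\sum_b\mu_b\,p_{\tau_t}(v,b)+\sum_b\sqrt{\Var G_b}
\leq\sum_b\mu_b\,p_{\tau_t}(v,b)+\sqrt{Q\cdot2Q\eta^2}.
\]
The last term is at most $2Q\eta=\frac1{8z}$. Averaging over the conditioning proves the lemma.
\end{proof}

\begin{lemma}\label{decodelem}
For every $t>\ell$, we have $\E\bigl[p_{\tau_t}(v,b_t)\bigr]\leq\sqrt{q\eps}=\frac1{4z}$.
\end{lemma}

\begin{proof}
Condition on $\omega$ and $x_\ell$. Then $\tau_t$ is fixed, $e$ is still a random edge, and
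$\psi(u):=a_t(\omega,u,x_\ell)$ is a labeling of $U_1$ with $b_t=\pi_e(\psi(u))$. Write $p$ for
$p_{\tau_t}$, and let $\Lambda:=\frac12\sqrt{q/\eps}$. Call $v\in U_2$ {\em heavy} if
$\sum_bp(v,b)>\Lambda$, and {\em light} otherwise. The endpoint $v$ of a random edge is uniform, so
by \eqref{listbd} it is heavy with probability at most $\frac q{4\Lambda}$.

Extend $\psi$ randomly to $U_2$, giving each light $v$ the label $b$ with probability at least
$p(v,b)/\Lambda$, for all $b$. This labeling satisfies a random edge with probability at least
$\frac1\Lambda\,\E\bigl[p(v,b_t)\cdot\mathbf 1_{v\text{ light}}\bigr]$, and this probability is at
most $\eps$. Since $p\leq1$, we conclude that
\[
\E[p(v,b_t)]\leq\frac q{4\Lambda}+\Lambda\eps=\sqrt{q\eps}=\frac1{8\gamma q}=\frac1{4z}.\qedhere
\]
\end{proof}

Combining \eqref{lowerbd} with Lemmas~\ref{hidelem} and~\ref{decodelem}, the random item is covered
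with probability at most $\frac12+z\bigl(\frac1{4z}+\frac1{8z}\bigr)=\frac78$. So the selection is
not a cover.\qed

\section{Approximation algorithms for \dvrp}\label{algs}
We now prove Theorem~\ref{algthm}. We first arrange that the regret of every fractional path is
small compared to the slack of all its clients. The splitting step below is
from~\cite{FriggstadS14}.

\begin{lemma}\label{split}
One can compute in polytime nonnegative weights $x_P$ on polynomially many rooted paths, of total
weight $k\leq16\LP$, such that every client is covered to an extent of at least $1$, and
$\reg(P)\leq\sigma_v/2$ whenever $x_P>0$ and $v$ is a client on $P$.
\end{lemma}

\begin{proof}
Start with the solution given by Lemma~\ref{lpsolve}. Let $P$ be a path in its support, ending at
$v'$, and let $v$ be a client on $P$. The portion of $P$ after $v$ has length at most $\sigma_v$,
so $d(r,v')\geq d(r,v)-\sigma_v$. Hence $\reg(P)\leq D-d(r,v')\leq2\sigma_v$.

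Let $g(v)$ be the regret of the prefix of $P$ that ends at $v$. It is non-decreasing along $P$. Cut
$[0,\reg(P)]$ into four intervals of equal length. This cuts the clients of $P$ into at most four
segments, according to their $g$-values. Joining a segment from $v_1$ to $v_2$ directly to $r$ gives
a rooted path of regret $g(v_2)-g(v_1)\leq\reg(P)/4$. Replace $P$ by these paths, each with weight
$x_P$.
\end{proof}

Let $\Delta\geq0$. A {\em layering} of $x$ with {\em tolerance} $\Delta$ divides the weighted paths
into classes $1,\ldots,M$ with integer bounds $0\leq R_1\leq\dots\leq R_M$. The weight of one path
may be shared between classes. We require that:
\begin{enumerate}[label=(L\arabic*),nosep]
\item every path in class $i$ has regret at most $R_i$;\label{layreg}
\item every client $v$ is covered to an extent of at least $\frac12$ by the classes $i$ with
$R_i\leq\sigma_v+\Delta$.\label{laycov}
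\end{enumerate}
By appending empty classes with bound $R_M$, we may assume that $M=2^h$. A {\em dyadic interval} is a
subset of $[M]$ of the form $\{(j-1)2^s+1,\ldots,j2^s\}$, where $0\leq s\leq h$ and $j\geq1$.

\bigskip
\noindent\fbox{\parbox{0.97\textwidth}{
{\bf Algorithm} \textsc{DVRP-Round} \qquad // rounding a layering with $M=2^h$ classes
\begin{enumerate}[topsep=0.5ex,itemsep=0.3ex]
\item For each client $v$, let $j_v$ be the largest $i$ with $R_i\leq\sigma_v+\Delta$. Using the
binary expansion of $j_v$, partition $[j_v]$ into at most $h+1$ dyadic intervals. Among these, let
$I_v$ be one whose classes cover $v$ to the largest extent.
\item For each dyadic interval $I$ such that $V_I:=\{v:I_v=I\}$ is nonempty, apply
Theorem~\ref{rvrp} with $S=V_I$ and $R=R_{\max I}$.
\item Return all the paths obtained.
\end{enumerate}}}

\subparagraph*{Analysis.}
One factor of $h+1$ is lost in choosing $I_v$, and another because each class is used by several
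intervals.

\begin{lemma}\label{round}
\textsc{DVRP-Round} covers $V$ with $O\bigl((h+1)^2k\bigr)$ rooted paths, each of length at most
$D+\Delta$.
\end{lemma}

\begin{proof}
The sets $V_I$ partition $V$, so every client is covered. A path computed for $I$ ends at some
$v\in V_I$, and $\max I\leq j_v$. So its length is at most
$d(r,v)+R_{\max I}\leq d(r,v)+\sigma_v+\Delta=D+\Delta$.

Let $k_I$ be the total weight of the classes in $I$. By \ref{laycov}, these classes cover each
$v\in V_I$ to an extent of at least $\frac1{2(h+1)}$. Delete the clients outside $V_I$ from their
paths, and multiply the weights by $2(h+1)$. By \ref{layreg}, this shows that
$\LP(V_I,R_{\max I})\leq2(h+1)k_I$. So we use $O((h+1)k_I)$ paths for $I$. Each class lies in
exactly $h+1$ dyadic intervals, so $\sum_Ik_I=(h+1)k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{algthm}]
By Lemma~\ref{round}, it suffices to exhibit suitable layerings of the solution $x$ from
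Lemma~\ref{split}. All paths in its support have regret at most $D$.

For part (a), take $\Delta=0$ and $R_i=2^{i-1}-1$, for $i=1,\ldots,\lceil\log(D+1)\rceil+1$. Put each
path $P$ in the first class $i$ with $\reg(P)\leq R_i$. Regrets are integers, so
$R_i\leq2\reg(P)\leq\sigma_v$ for every client $v$ on $P$. Hence \ref{laycov} holds, and
$M=O(\log D)$.

For part (b), take $\Delta=0$ and sort the paths by regret. Cut the sorted list into consecutive
classes of weight $\frac12$, except that the last class may be lighter. Let $R_i$ be the largest
regret in class $i$. Then $M=O(\LP)$. Consider a client $v$. If no class has $R_i>\sigma_v$, then
\ref{laycov} clearly holds for $v$. Otherwise, let $i$ be the first such class. Paths in later
classes have regret greater than $\sigma_v$, so they do not contain $v$, and class $i$ has weight at
most $\frac12$. Thus the classes before $i$ cover $v$ to an extent of at least $\frac12$.

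For part (c), take $\Delta=\eps D$ and $R_i=\lfloor2^{i-1}\eps D\rfloor$, for
$i=1,\ldots,\lceil\log\frac1\eps\rceil+1$. Again, put each path $P$ in the first class $i$ with
$\reg(P)\leq R_i$. Then $R_i\leq\max\{\eps D,2\reg(P)\}\leq\sigma_v+\eps D$ for every client $v$ on
$P$, and $M=O(\log\frac1\eps)$.
\end{proof}

\section{Solving the LP and constructing the mixing maps}\label{deferred}
\begin{proof}[Proof of Lemma~\ref{lpsolve}]
The dual of \eqref{lp} maximizes $y(V)$ over $y\geq0$, subject to $y(P)\leq1$ for every feasible path
$P$. For an integer $K\geq1$, run the ellipsoid method on the dual constraints together with
$y(V)\geq K$. Given $y\geq0$ with $y(V)\geq K$, run a $3$-approximation algorithm for
orienteering~\cite{ChekuriKP12} with rewards $y$ and budget $D$. If it returns a path with $y(P)>1$,
use this constraint as the separating hyperplane. Otherwise, $y/3$ is dual-feasible, so $K\leq3\LP$,
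and we abort the run.

Let $K$ be the smallest value for which the run is not aborted. Then $K\leq3\LP+1\leq4\LP$. This run
generates polynomially many path constraints, which together with $y\geq0$ rule out $y(V)\geq K$. By
LP duality, the restriction of \eqref{lp} to these paths has a solution of value less than $K$, and
we can find it in polytime.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{mix}]
We use the Margulis--Gabber--Galil graphs~\cite{GabberG81}; see~\cite[Theorem 8.2]{HooryLW06}. For
every perfect square, they provide an explicit $8$-regular multigraph with that many vertices. Its
random-walk matrix is symmetric, and has norm at most $5\sqrt2/8<1$ on functions of mean zero.

Take the $j$-th power of this graph on the vertex set $X$. It has degree $W:=8^j$, and its
random-walk matrix $B$ has norm at most $\lambda:=(5\sqrt2/8)^j$ on functions of mean zero. Choose
the least $j\geq1$ with $\frac1W+\lambda^2\leq\eta^2$. Then $j=O(\log\frac1\eta)$, so
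$W\leq\eta^{-O(1)}$.

Identify $[W]$ with the field $\mathbb F$ of order $W$, and index the $W$ neighbors of each vertex,
with multiplicity, by $\mathbb F$. Let $Y:=X\times\mathbb F^2$, and let $\phi_w(x,s,s')$ be the
neighbor of $x$ with index $s+s'w$. For uniform $y\in Y$, the point $\phi_w(y)$ is a random neighbor
of a uniform vertex, and so it is uniform. This proves part (a).

For part (b), let $g_w:=f_w-\E f_w$. If $w\neq w'$, then $(s+s'w,\,s+s'w')$ is uniform on
$\mathbb F^2$. So given $x$, the points $\phi_w(y)$ and $\phi_{w'}(y)$ are independent random
neighbors of $x$. The covariance of $f_w\circ\phi_w$ and $f_{w'}\circ\phi_{w'}$ is therefore
$\langle Bg_w,Bg_{w'}\rangle\leq\lambda^2\|g_w\|\|g_{w'}\|$. It follows that
\[
\Var\bar f\leq\frac1{W^2}\sum_w\|g_w\|^2+\lambda^2\Bigl(\frac1W\sum_w\|g_w\|\Bigr)^2
\leq\Bigl(\frac1W+\lambda^2\Bigr)\cdot\frac1W\sum_w\|f_w\|^2.\qedhere
\]
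\end{proof}

\end{document}
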